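\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\LL{\Lambda}
\def\CML{\mathcal C(\Lambda)}
\def\TT{\mathcal T}
\def\II{\mathcal I}
\def\EE{\mathbb E}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ext{\operatorname{Ext}}
\def\Aut{\operatorname{Aut}}
\def\add{\operatorname{add}}
\def\rad{\operatorname{rad}}
\def\rank{\operatorname{rank}}
\def\rk{\operatorname{rk}}
\def\gr{\operatorname{gr}}
\def\Rep{\operatorname{Rep}}

\title{The second Brauer--Thrall theorem for Gorenstein orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
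\subjclass[2020]{Primary 16G60; Secondary 13C14, 16G30.}

\begin{document}

\begin{abstract}
Let $R$ be a complete equicharacteristic Cohen--Macaulay local ring with algebraically closed residue field $k$, and let $\LL$ be a Gorenstein $R$-order which is an isolated singularity.
We prove that, if $\LL$ has infinite Cohen--Macaulay representation type, then there are infinitely many ranks in each of which $\LL$ has infinitely many indecomposable maximal Cohen--Macaulay modules.
The order may be noncommutative and of any dimension.
For uncountable $k$, we show that countably infinite representation type cannot occur, which answers a question raised by Hiramatsu and Yoshino.
\end{abstract}
\maketitle

\section{Introduction}

The Brauer--Thrall problems ask how many indecomposable modules a ring must have once it has infinitely many.
For finite dimensional algebras, the second problem was settled by the work of Nazarova and Roiter, Bautista, and Bongartz.
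The proof rests on multiplicative bases \cite{BGRS} and covering theory.

\begin{theorem}[\cite{NR,Ba85,Bo85}]\label{Intro1}
A representation-infinite finite dimensional algebra over an algebraically closed field has infinitely many indecomposable modules in each of infinitely many dimensions.
\end{theorem}

Much less is known for maximal Cohen--Macaulay (abbr.\ MCM) modules; see the survey \cite{LW13}.
The ring $k[[x,y]]/(y^2)$ has countably infinite CM representation type, so the natural setting is that of isolated singularities.
There the analogue of Theorem \ref{Intro1} is known for hypersurfaces \cite{D87,PR91} and for commutative rings of dimension one \cite{KW11}.
Huneke and Leuschke \cite{HL03} asked whether an isolated singularity with only countably many indecomposable MCM modules has only finitely many; see \cite{St} for graded cases.

Hiramatsu and Yoshino \cite{HY} recently met the same question for orders.
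They showed that a Gorenstein order whose stable category has Krull--Gabriel dimension $1$ would be an isolated singularity of countably infinite CM representation type.
They left open whether Gorenstein isolated singularities of that type exist.

In this paper we answer their question by proving the second Brauer--Thrall theorem for Gorenstein orders.
Let $k$ be an algebraically closed field and $R$ a complete Cohen--Macaulay local $k$-algebra with residue field $k$.
Ranks are taken over a fixed Noether normalization of $R$, and modules are counted up to isomorphism.
The main result is the following finiteness criterion.

\begin{theorem}[Theorem \ref{E1}]\label{Intro2}
Let $\LL$ be a Gorenstein $R$-order which is an isolated singularity.
If $\LL$ has only finitely many MCM modules of each rank, then it is of finite CM representation type.
\end{theorem}

Together with a version of Smal\o's inductive step \cite{Sm80}, this gives the full statement.

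\begin{theorem}[Theorem \ref{F3}]\label{Intro3}
Let $\LL$ be a Gorenstein $R$-order which is an isolated singularity of infinite CM representation type.
Then, for infinitely many $m$, there are infinitely many indecomposable MCM $\LL$-modules of rank $m$.
If $k$ is uncountable, then for infinitely many $m$ there are uncountably many.
\end{theorem}

The case $\LL=R$ answers the question of Huneke and Leuschke for Gorenstein rings over an uncountable algebraically closed field.
We do not use Theorem \ref{Intro1}, so the case $R=k$ gives a proof of it for self-injective algebras which needs neither multiplicative bases nor covering theory.
Non-Gorenstein orders and mixed characteristic are not treated here.

Let us describe the proof of Theorem \ref{Intro2}.
A counterexample has an infinite orbit under the Auslander--Reiten translation $\tau$.
Averaging along this orbit gives a $\tau$-invariant real valued rank function on the stable category.
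By deforming a generator, we find an object $X$ such that all morphisms $X\to\tau X$ have rank zero.
The key point is that the universal extensions by $X$ of the modules in the orbit decompose, up to a negligible summand, into copies of \emph{finitely many} indecomposables.
Their limiting multiplicities form a real vector in the radical of an integral quadratic form.
Dirichlet approximation replaces it by an integral vector, and this contradicts a count of orbits in the manner of Tits.

Several of the tools have known antecedents.
Rank functions of this kind are studied in \cite{CB94,CL21}.
The towers of Section \ref{B} are modelled on those used for degenerations and tubes in \cite{Z00,Kr98,Ri}.
Lemma \ref{D2} adapts a classical bound from the theory of vector space categories \cite{NR,GR92}.

As an application, the assumption on the representation type in \cite{HY} can be removed in our setting.

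\begin{corollary}[Corollary \ref{F4}]
Suppose that $k$ is uncountable, and let $\LL$ be any Gorenstein $R$-order.
Then $\operatorname{KGdim}\operatorname{mod}\underline{\mathcal C}(\LL)\neq1$.
\end{corollary}

Section \ref{A} fixes the notation and gives two lemmas on cones.
In Section \ref{B} we find an infinite $\tau$-orbit.
The rank function and the object $X$ are constructed in Section \ref{C}, and the universal extensions are decomposed in Section \ref{D}.
Theorems \ref{Intro2} and \ref{Intro3} are proved in Sections \ref{E} and \ref{F}.

\section{Preliminaries}\label{A}

Let $k$ and $R$ be as in the introduction.
Fix a Noether normalization $S=k[[x_1,\dots,x_d]]\subseteq R$ with maximal ideal $\n$.
An $R$-order is a module-finite $R$-algebra $\LL$ which is free over $S$.
A finitely generated $\LL$-module is MCM if it is free over $S$, and $\CML$ denotes the category of MCM modules.
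Until Corollary \ref{F4}, we assume that $\LL$ is \emph{Gorenstein}, that is, $\Hom_S(\LL,S)$ is projective, and an \emph{isolated singularity}, that is, $\operatorname{gl.dim}\LL_\p=\dim R_\p$ for all nonmaximal primes $\p$.

Then $\CML$ is a Frobenius category, and its stable category $\TT=\underline{\mathcal C}(\LL)$ is a Hom-finite Krull--Schmidt triangulated category.
The symbols $\Hom$, $\End$ and $\Aut$ without subscripts refer to $\TT$, and $\hom(A,B)=\dim_k\Hom(A,B)$.
We have $\Hom(C,A[1])=\Ext^1_\LL(C,A)$.
Auslander--Reiten (abbr.\ AR) duality \cite{A78} gives an autoequivalence $\tau$ of $\TT$, commuting with the shift, and a bifunctorial perfect pairing
\begin{equation}\label{AR}
\langle\ ,\ \rangle:\Hom(C,A[1])\times\Hom(\tau^{-1}A,C)\to k .
\end{equation}
In particular, $\TT$ has AR triangles.

Let $L\to\LL/\rad\LL$ be a right $\CML$-approximation, as in \cite[\S4]{HY}.
We put $G=\tau^{-1}L[-1]$ and
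$$|M|=\hom(G,M)=\hom(M,L).$$

\begin{lemma}\label{A1}
\begin{enumerate}[\rm(1)]
\item If $M\in\CML$ has no projective summand, then $\rank M\le|M|\rank\LL$.
\item For each $A\in\TT$, there is a constant $c$ such that $\hom(A,M)$ and $\hom(M,A)$ are at most $c\min\{\rank M,|M|\}$ for all $M\in\CML$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every map $M\to\LL/\rad\LL$ lifts to $L$, and no nonzero one factors through a projective module.
Hence $|M|\ge\dim_kM/\rad M$.

(2) Take a system of parameters $\mathbf z$ of $S$ annihilating $\End(A[1])$.
It annihilates $\Ext^1_\LL(A[1],N)$ for every $\LL$-module $N$.
Dividing by one parameter at a time, we see that $\Hom(A,M)=\Ext^1_\LL(A[1],M)$ embeds into $\Ext^1_\LL(A[1],M/\mathbf zM)$.
The dimension of the latter is bounded by a multiple of $\rank M$.
The remaining bounds follow from (1) and \eqref{AR}.
\end{proof}

\begin{definition}
We call $\LL$ \emph{discrete} if it has only finitely many MCM modules of each rank.
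\end{definition}

If $\LL$ is discrete, then $\TT$ has only finitely many objects $M$ with $|M|$ below a given bound.
In particular, the morphisms between two fixed objects have only finitely many cones.

\begin{lemma}\label{A2}
If $\LL$ is discrete, then for all $A,B\in\TT$,
$$\bigl|\hom(A,B)-\hom(A,\tau B)\bigr|\le\hom(A,A)+\hom(B,B).$$
\end{lemma}

\begin{proof}
Only finitely many objects $K$ occur in triangles $K\xrightarrow{j}A\xrightarrow{f}B\to K[1]$.
Choose $f$ so that $\Hom(K,f)$ has maximal rank for all these $K$, and consider its triangle.
In a linear space of linear maps over an infinite field, every member sends the kernel of a member of maximal rank into the image of that member.
Hence $gj\in f\circ\Hom(K,A)$ for all $g:A\to B$.
The kernel of $g\mapsto gj$ is $\End(B)f$, so
\begin{align*}
\hom(A,B)&\le\hom(B,B)+\hom(K,A)\\
&\le\hom(B,B)+\hom(A,A)+\hom(B,A[1]).
\end{align*}
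By \eqref{AR}, $\hom(B,A[1])=\hom(A,\tau B)$.
The same inequality for the pair $(B,A[1])$ gives the other bound.
\end{proof}

\begin{lemma}\label{A3}
Suppose that $\LL$ is discrete, and let $A,B\in\TT$.
The morphisms $f:A\to B$ satisfying one of the following conditions form finitely many orbits under $\Aut(A)\times\Aut(B)$.
\begin{enumerate}[\rm(a)]
\item $f^*:\Hom(B,A[1])\to\Hom(A,A[1])$ is injective.
\item $f[1]_*:\Hom(B,A[1])\to\Hom(B,B[1])$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Complete $f$ to a triangle $A\to B\to C\to A[1]$.
In case (a), the map $C\to A[1]$ is a left $\add A[1]$-approximation.
By the Krull--Schmidt property, two such approximations with the same source and target differ by an automorphism of the target.
Thus $C$ determines the triangle up to isomorphism.
In case (b), the map $B\to C$ is a right $\add B$-approximation, and the same argument applies.
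\end{proof}

Let $\Rep_m$ be the set of $\LL$-module structures on the $S$-module $S^m$.
It is the set of solutions in $S$ of a finite system of polynomial equations over $S$.
For such systems we have strong approximation.

\begin{theorem}[\cite{PP75}]\label{A4}
Given a finite system of polynomial equations over $S$ and an integer $n$, there is $N\ge n$ such that every solution modulo $\n^N$ is congruent modulo $\n^n$ to a solution in $S$.
\end{theorem}

\section{Towers of modules}\label{B}

In this section, we show that towers of self-extensions over a discrete order almost decompose, and we use this to exclude tubes.

\begin{definition}
A \emph{tower} consists of modules $X_r\in\CML$ for $r\ge0$, with $X_0=0$, and maps $\iota:X_r\to X_{r+1}$ and $\pi:X_{r+1}\to X_r$ such that
$$0\to X_r\xrightarrow{(\iota,\pi)}X_{r+1}\oplus X_{r-1}\xrightarrow{(\pi,-\iota)}X_r\to0$$
is exact for each $r\ge1$.
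\end{definition}

These sequences are bicartesian squares.
Pasting them gives exact sequences
\begin{equation}\label{paste}
0\to X_s\xrightarrow{\iota^r}X_{r+s}\xrightarrow{\pi^s}X_r\to0 .
\end{equation}

\begin{proposition}\label{B1}
Suppose that $\LL$ is discrete, and let $(X_r)$ be a tower.
There are $X'\in\CML$ with $\rank X'=\rank X_1$ and an integer $e\ge0$ such that
$X_r\cong (X')^{r-e}\oplus B_r$ for all $r\ge e$, where $\rank B_r=e\rank X_1$.
\end{proposition}

\begin{proof}
Let $M$ be the inverse limit of the $X_r$ along $\pi$, with a variable $t$ acting by $\iota\pi$.
By \eqref{paste}, $t$ is regular on $M$ and $M/t^rM\cong X_r$.
Thus $M$ is a $\LL[[t]]$-module, free of rank $m=\rank X_1$ over $S[[t]]$.
Let $K$ be an algebraic closure of $k((t))$, and put $S_K=K[[x_1,\dots,x_d]]$.
The map $S[[t]]\to S_K$ is flat by the local criterion for flatness.
Put $M_K=M\otimes_{S[[t]]}S_K$.

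Given $n$, take $N$ as in Theorem \ref{A4} for the equations of $\Rep_m$.
The solutions modulo $\n^N$ form an affine algebraic set over $k$.
Each of its $k$-points is isomorphic modulo $\n^n$ to one of the finitely many MCM modules of rank $m$.
This is a constructible condition, so it also holds for the $K$-points.
Hence there is $X'\in\Rep_m$ such that $X'\otimes_SS_K$ and $M_K$ are isomorphic modulo $\n^n$ for infinitely many $n$.
By the Artin--Rees lemma, for large $n$ such an isomorphism is congruent modulo $\n$ to a homomorphism.
Therefore $X'\otimes_SS_K\cong M_K$.

By flatness, the homomorphisms $X'\otimes_SS_K\to M_K$ are generated over $S_K$ by the $\LL[[t]]$-homomorphisms $X'[[t]]\to M$.
Since $k$ is infinite, one of the latter, say $\varphi$, has nonzero determinant modulo $\n$.
The adjugate of $\varphi$ is again $\LL[[t]]$-linear.
Multiplying it by a unit, we obtain $\psi:M\to X'[[t]]$ with $\psi\varphi\equiv t^e$ modulo $\n$, for some $e$.

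Now reduce $\varphi$ and $\psi$ modulo $t^r$.
The composite
$$\bigoplus_{0\le j<r-e}X't^j\xrightarrow{\ \varphi\ }X_r\xrightarrow{\ \psi\ }\bigoplus_{0\le j<r}X't^j\longrightarrow\bigoplus_{e\le j<r}X't^j$$
is invertible modulo $\n$, and hence invertible.
\end{proof}

\begin{proposition}\label{B2}
If $\LL$ is discrete and of infinite CM representation type, then some indecomposable object of $\TT$ has an infinite $\tau$-orbit.
\end{proposition}

\begin{proof}
Assume that all orbits are finite.
We first find a tube.
Let $A$ lie in a finite component of the AR quiver of $\TT$.
The radical is nilpotent on this component, so repeated factorization through left almost split maps shows that $\Hom(A,-)$ vanishes on the indecomposables outside it.
Since $\Hom(G,-)$ vanishes on no nonzero object, there must be an infinite component.

Let $\Delta$ be the valued graph of $\tau$-orbits of an infinite component, where $a_{OO'}$ counts the summands from $O'$ in the middle term of the AR triangle starting at a member of $O$.
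Choose $G'\cong\tau G'$ having $G$ as a summand.
Then $f=\hom(G',-)$ is constant on orbits, positive, and unbounded by discreteness.
It satisfies $2f(O)\ge\sum_{O'}a_{OO'}f(O')$.
By \cite{HPR}, a connected valued graph without loops which has such a function is $A_\infty$.
If $\Delta$ had a loop, its bipartite double cover would be $A_\infty$, which is impossible because $A_\infty$ has no nontrivial automorphism.
Thus $\Delta=A_\infty$.
So the component consists of pairwise nonisomorphic objects $U^i_r$ $(i\in\mathbb Z/p,\ r\ge1)$, for some $p\ge1$, with AR triangles
$$U^i_r\to U^i_{r+1}\oplus U^{i+1}_{r-1}\to U^{i+1}_r\to U^i_r[1],\qquad U^i_0=0 .$$

We construct modules $X^i_r$ isomorphic to $U^i_r$ in $\TT$, with $X^i_0=0$, and exact sequences
\begin{equation}\label{mesh}
0\to X^i_r\xrightarrow{(\iota,\pi)}X^i_{r+1}\oplus X^{i+1}_{r-1}\xrightarrow{(\pi,-\iota)}X^{i+1}_r\to0
\end{equation}
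which induce AR triangles.
For $r=1$ we take the AR sequences.
Let $r\ge2$, and suppose that the sequences have been constructed at all levels below $r$.
As in \eqref{paste}, each $\iota$ is injective with MCM cokernel.

We claim that, for $m<r$, each radical morphism $v:X^j_m\to X^{j'}_m$ in $\TT$ has the form $a\iota+\pi b$.
Modulo morphisms of this form, the AR triangles give $v=\iota v'\pi$ with $v':X^{j+1}_{m-1}\to X^{j'}_{m-1}$.
By induction on $m$, we have $v'=\lambda+a'\iota+\pi b'$, where $\lambda$ is a scalar which is zero unless $j'=j+1$.
The relation $\iota\pi=\pi\iota$ now proves the claim.
The claim also holds for module homomorphisms, because maps factoring through a projective module factor through $\iota$.

Put $N=X^{i+1}_{r-1}$, and let $0\to X^i_r\xrightarrow{\mu}E\xrightarrow{\nu}X^{i+1}_r\to0$ induce an AR triangle.
There are $q:E\to N$ and $s:N\to E$ with $q\mu=\pi$ and $\nu s=\iota$.
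Since $\pi$ and $\iota$ are irreducible in $\TT$, both $q$ and $s$ split in $\TT$.
As $N$ occurs once in $E$, the morphism $qs$ is invertible in $\TT$.
By the claim, $qs=\lambda+a\iota+\pi b$ with $\lambda\in k^\times$.
Replacing $q$ by $q-a\nu$ and $s$ by $s-\mu b$, we may assume that $qs=\lambda$.
Put $X^i_{r+1}=\ker q$.
Then $E\cong X^i_{r+1}\oplus N$, and replacing $\nu$ by $-\lambda\nu$ gives \eqref{mesh}.

The modules $X_r=\bigoplus_iX^i_r$ form a tower, and each has exactly $p$ nonprojective indecomposable summands.
Hence the module $X'$ of Proposition \ref{B1} is projective.
Then the $U^i_r$ have bounded rank, contrary to discreteness.
\end{proof}

\section{A rank function}\label{C}

From now until the end of Section \ref{E}, we assume that $\LL$ is \emph{discrete and of infinite CM representation type}.

Take an indecomposable $Z$ with infinite $\tau$-orbit, and put $s_j=|\tau^jZ|$.
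Then $s_j\to\infty$, and $s_{j+1}-s_j$ is bounded by Lemma \ref{A2}.
For each $n\ge1$, choose $j_n$ with $s_{j_n}\ge n^2$, and put
$$Y_n=\bigoplus_{j=j_n}^{j_n+n-1}\tau^jZ,\qquad y_n=|Y_n| .$$
Then $y_n/(ns_{j_n})\to1$.
All limits in $n$ are taken along a fixed nonprincipal ultrafilter, and $o(y_n)$ denotes a sequence whose ratio to $y_n$ has limit zero.

\begin{definition}
For $g:A\to B$ and $V\in\TT$, let $\rk_V(g)$ be the rank of $g^*:\Hom(B,V)\to\Hom(A,V)$.
We put
$$\rho(g)=\lim_n\frac{\rk_{Y_n}(g)}{y_n},\qquad\rho(A)=\rho(1_A).$$
We call $g$ \emph{null} if $\rho(g)=0$.
\end{definition}

The limits are finite by Lemma \ref{A1}.
The function $\rho$ inherits the usual inequalities for ranks of sums, products and triangular matrices.
In particular, the null morphisms form an ideal $\II$ of $\TT$.
We write
$$H(A,B)=\Hom(A,B)/\II(A,B),\qquad h(A,B)=\dim_kH(A,B).$$
Since $\rk_{\tau Y_n}(g)-\rk_{Y_n}(g)=O(s_{j_n})$, we have $\rho(\tau g)=\rho(g)$.
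Consequently, for each integer $i$,
\begin{equation}\label{small}
\rho(Y_n[i])=n\rho(Z[i])=o(y_n).
\end{equation}

\begin{lemma}\label{C1}
For $A,B\in\TT$, there is $\delta>0$ with the following property.
If $A'\in\add A$ and the $\kappa$ components of $g:A'\to B^\kappa$ are linearly independent in $H(A',B)$, then $\rho(g)\ge\delta\kappa$.
The same holds for morphisms $B^\kappa\to A'$.
\end{lemma}

\begin{proof}
The subspaces of $\Hom(A,B)$ spanned by $\{f\mid\rho(f)<\varepsilon\}$ stabilize as $\varepsilon\to0$.
On such a subspace $\rho\le\varepsilon\hom(A,B)$, so the stable one is $\II(A,B)$.
Hence there is $\delta_0>0$ with $\rho(f)\ge\delta_0$ for every $f:A\to B$ which is not null.

We may assume that $A'=A^m$ and $h(A,B)>0$.
Put the components of $g$ in echelon form in $H(A,B)^m$.
At least $\kappa/h(A,B)$ of the $m$ positions occur as the first nonzero position of a row.
Choosing one row for each of them, we obtain a square submatrix which is triangular modulo $\II$ and has no null diagonal entry.
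Thus $\rho(g)\ge\delta_0\kappa/h(A,B)$.
The second statement is dual.
\end{proof}

Let $\EE(C,A)\subseteq\Hom(C,A[1])$ be the annihilator of $\II(\tau^{-1}A,C)$ under \eqref{AR}.
It is functorially dual to $H(\tau^{-1}A,C)$.

\begin{lemma}\label{C2}
If $\eta\in\EE(C,A)$, then $\eta[i]$ is null for every $i$.
\end{lemma}

\begin{proof}
Fix $i$, and let $\mathcal N$ be the space of all $\eta:C\to A[1]$ with $\eta[i]$ null.
It suffices to show that each $g:\tau^{-1}A\to C$ orthogonal to $\mathcal N$ is null.
Put $\kappa_n=\rk_{Y_n}(g)$.
By \eqref{AR}, there are $v_j:C\to Y_n$ and $w_l:Y_n\to A[1]$, for $1\le j,l\le\kappa_n$, with
$$\langle w_lv_j,g\rangle=\langle w_l,v_jg\rangle=\delta_{jl}.$$
The rows of the matrix $(w_lv_j)[i]$ are therefore linearly independent modulo $\II$.
This matrix factors through $Y_n[i]$.
Lemma \ref{C1} and \eqref{small} give $\kappa_n=o(y_n)$.
\end{proof}

We can now construct the object $X$.

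\begin{proposition}\label{C3}
There is $X\in\TT$ with the following properties.
\begin{enumerate}[\rm(1)]
\item There are a null morphism $g$ and a constant $c$ such that
$|V|\le c\,(\hom(X,V)+\rk_V(g))$ for all $V\in\TT$.
\item Every morphism $\tau^{-1}X\to X$ is null. Equivalently, $\EE(X,X)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Represent $G$ by a module, and let $U$ be the direct sum of the finitely many MCM modules of the same rank.
Among these modules, choose $X$ satisfying (1) with $\hom(X,U)$ minimal.
This is possible because $G$ satisfies (1).
Assume that there is $0\ne\eta_1\in\EE(X,X)$.

We construct a tower with $X_1=X$ in which $0\to X\to X_{r+1}\xrightarrow{\pi}X_r\to0$ has class $\eta_r\in\EE(X_r,X)$.
The class $\eta_1$ defines $X_2$.
Suppose that $X_r$ has been constructed, with $r\ge2$.
The long exact sequences give
\begin{equation}\label{count}
r\hom(X,V)=\hom(X_r,V)+\sum_{j<r}\bigl(\rk_V(\eta_j)+\rk_V(\eta_j[-1])\bigr).
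\end{equation}
By Lemma \ref{C2}, $\rho(X_r)=r\rho(X)$, and likewise for $r-1$.
The map $\iota:X_{r-1}\to X_r$ has cone $X$, so the cokernel of $\Hom(\iota,Y_n)$ has dimension $o(y_n)$.
Hence $\rho(\iota f)=\rho(f)$ for every morphism $f$ into $X_{r-1}$.
Thus $H(\tau^{-1}X,\iota)$ is injective, and dually $\EE(X_r,X)\to\EE(X_{r-1},X)$ is surjective.
Choose $\eta_r$ with $\eta_r\iota=\eta_{r-1}$.
It defines $X_{r+1}$, and the pullback square along $\iota$ is the next square of the tower.

Take $X'$, $e$ and $B_r$ as in Proposition \ref{B1}.
There are only finitely many modules $B_r$, so $\hom(B_r,V)\le c_1|V|$ with $c_1$ independent of $r$.
By (1) and \eqref{count}, for each $r>e$ there is a null morphism $g_r$ with
$$|V|\le c\Bigl(\hom(X',V)+\frac{c_1}{r}|V|+\rk_V(g_r)\Bigr)\qquad\text{for all }V.$$
Taking $r>2cc_1$, we see that $X'$ satisfies (1).

On the other hand, \eqref{paste} gives
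$$(2r-e)\hom(X',U)\le\hom(X_{2r},U)\le r\hom(X_2,U).$$
Since $X$ is a summand of $U$ and $\eta_1\ne0$, we have $\hom(X_2,U)<2\hom(X,U)$.
Letting $r\to\infty$, we get $\hom(X',U)<\hom(X,U)$.
This contradicts the choice of $X$.
\end{proof}

We fix such an $X$.
Deleting repeated summands, we may assume that $X$ is basic.
Property (1) for $V=Y_n$ shows that $\rho(X)>0$.

\section{Universal extensions}\label{D}

We now suppress the index $n$ and write $Y=Y_n$ and $y=y_n$.
Constants are always independent of $n$.
Let $u=\hom(Y,X[1])$, and consider the triangle
\begin{equation}\label{tri}
X^u\xrightarrow{\alpha}E\xrightarrow{\beta}Y\xrightarrow{\xi}X^u[1]
\end{equation}
in which the components of $\xi$ form a basis of $\Hom(Y,X[1])$.
By \eqref{AR}, $\lim u/y=\rho(\tau^{-1}X)=\rho(X)$.
In particular $|E|=O(y)$.
The aim of this section is to prove the following.

\begin{proposition}\label{D0}
There are indecomposables $E_1,\dots,E_q$, independent of $n$, such that
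$E\cong\bigoplus_{j=1}^qE_j^{m_j}\oplus E^\flat$ with $\lim m_j/y>0$ and $|E^\flat|=o(y)$.
\end{proposition}

We first check that $\alpha$ satisfies condition (a) of Lemma \ref{A3} and almost satisfies condition (b).

\begin{lemma}\label{D1}
\begin{enumerate}[\rm(1)]
\item The map $\alpha^*:\Hom(E,X[1])\to\Hom(X^u,X[1])$ is injective.
\item There is a direct summand $X^{u'}$ of $X^u$, with $u-u'=o(y)$, such that the restriction $\alpha'$ of $\alpha$ induces an injection $\Hom(E,X^{u'}[1])\to\Hom(E,E[1])$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This holds because every morphism $Y\to X[1]$ factors through $\xi$.

(2) The kernel of $\Hom(X,X^u[1])\to\Hom(X,E[1])$ is $\xi\circ\Hom(X,Y)$.
By \eqref{AR}, $\xi v=0$ if and only if $vf=0$ for all $f:\tau^{-1}X\to X$.
These $f$ are null, so the kernel has dimension $o(y)$.
It therefore projects injectively to some set of $o(y)$ factors of $\Hom(X,X[1])^u$.
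Let $X^{u'}$ consist of the other factors.
Then $\Hom(X,X^{u'}[1])\to\Hom(X,E[1])$ is injective.
If $w:E\to X^{u'}[1]$ satisfies $\alpha'[1]w=0$, it follows that $w\alpha=0$, and $w=0$ by (1).
\end{proof}

\begin{lemma}\label{D2}
There are a constant $c_2$ and a sequence $\epsilon=o(y)$ such that $\hom(X,E')\le c_2\nu+\epsilon$ whenever $E'$ is a direct summand of $E$ having $\nu$ indecomposable summands.
\end{lemma}

\begin{proof}
Let $P$ be an indecomposable summand of $X$, and put
$$F(M)=F_P(M)=\Hom(P,M)\big/\Hom(X,M)\rad(P,X).$$
The sum of the spaces $F_P(M)$ is the top of the $\End(X)$-module $\Hom(X,M)$.
Hence $\hom(X,M)\le\hom(X,X)\sum_P\dim F_P(M)$.
Write $E=\bigoplus_jE_j^{m_j}$ with pairwise nonisomorphic indecomposables $E_j$, and put $v_j=\dim F(E_j)$.
It suffices to show, for each $P$, that
\begin{equation}\label{heavy}
\sum_{v_j>64}m_jv_j\le2(u-u').
\end{equation}

Take a composition series $(F_l)$ of the $\End(E)$-module $F(E)$, with factors $W_l=F_l/F_{l-1}$.
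We say that $l$ has type $j$ if $W_l$ is the simple module $k^{m_j}$ belonging to $E_j$.
There are $v_j$ indices of type $j$.
A subspace $U$ of $F(E)$ or of $F(E^2)=F(E)^2$ determines subspaces $\gr_lU$ of $W_l$ or of $W_l^2$.

For $A\in\add X$ and $f:A\to E^2$, let $U(f)$ be the image of $F(f)$.
Automorphisms of $A$ do not change $U(f)$.
An automorphism of $E^2$ acts on all the spaces $W_l^2$ of type $j$ through a single element of $\mathrm{GL}_{2m_j}(k)$.
Let $U'\subseteq U\subseteq F(E)$ be the images of $F(\alpha')$ and $F(\alpha)$, and put
$$\sigma_l=\dim W_l/\gr_lU,\qquad\sigma'_l=\dim\gr_lU' .$$

Choose arbitrary subspaces $L_l\subseteq(W_l/\gr_lU)^2$ of dimension $\sigma_l$.
Lift a basis of each $L_l$ to $F_l^2$, and then to morphisms $P\to E^2$.
Adjoining these morphisms to $\alpha\oplus\alpha$ gives
$$f:X^{2u}\oplus P^{\sum\sigma_l}\to E^2.$$
By a count of dimensions, $\gr_lU(f)$ is the inverse image of $L_l$ in $W_l^2$.
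By Lemma \ref{D1}(1), $f$ satisfies condition (a) of Lemma \ref{A3}.
Therefore the tuples $(\gr_lU(f))_{l\text{ of type }j}$ so obtained lie in finitely many $\mathrm{GL}_{2m_j}(k)$-orbits.
They fill a product of Grassmannians of dimension $\sum\sigma_l^2$, and hence
$$\sum_{l\text{ of type }j}\sigma_l^2\le4m_j^2 .$$

Next choose arbitrary subspaces $L'_l\subseteq(\gr_lU')^2$ of dimension $\sigma'_l$.
Lift their bases to $(U'\cap F_l)^2$, and then to $F(X^{2u'})=k^{2u'}$.
The lifted vectors are linearly independent, so they define a split monomorphism $P^{\sum\sigma'_l}\to X^{2u'}$.
Its composite $f$ with $\alpha'\oplus\alpha'$ has $\gr_lU(f)=L'_l$, and it satisfies condition (b) by Lemma \ref{D1}(2).
As before, $\sum_{l\text{ of type }j}(\sigma'_l)^2\le4m_j^2$.

Put $e_j=\sum_{l\text{ of type }j}(m_j-\sigma_l-\sigma'_l)\ge0$.
Then $\sum_je_j=\dim U/U'\le u-u'$.
The Cauchy--Schwarz inequality gives $m_jv_j\le4m_j\sqrt{v_j}+e_j$.
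If $v_j>64$, it follows that $m_jv_j\le2e_j$.
This proves \eqref{heavy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{D0}]
Let $g:A\to B$ and $c$ be as in Proposition \ref{C3}(1).
For an integer $N$, let $E'$ be the sum of those indecomposable summands $M$ in a decomposition of $E$ which have $|M|>N$.
By Lemma \ref{D2},
$$\hom(X,E')\le\frac{c_2}{N}|E'|+o(y).$$
Composition with $\beta$ sends $\Hom(B,E')g$ into $\Hom(B,Y)g$.
By \eqref{tri}, each morphism in its kernel factors through $\add X$.
Hence
$$\rk_{E'}(g)\le\rk_Y(g)+\hom(A,X)\hom(X,E').$$
Since $g$ is null, Proposition \ref{C3}(1) gives $|E'|\le(c_3/N)|E'|+o(y)$, with $c_3$ independent of $N$.
Fixing $N>2c_3$, we get $|E'|=o(y)$.
There are only finitely many indecomposables $M$ with $|M|\le N$.
We obtain $E^\flat$ by adding to $E'$ all copies of those whose multiplicity in $E$ is $o(y)$.
\end{proof}

\section{Finite CM representation type}\label{E}

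In this section, we derive a contradiction from the assumption made in Section \ref{C}.
This proves the following theorem.

\begin{theorem}\label{E1}
If $\LL$ is discrete, then it is of finite CM representation type.
\end{theorem}

We identify $a=(a_0,\dots,a_q)\in\mathbb R^{q+1}$ with the formal sum $\sum_{j\ge1}a_j[E_j]-a_0[X]$, and extend $h$ bilinearly to formal sums of objects.
Then $a\mapsto h(a,a)$ is an integral quadratic form.
Put
$$\theta=\lim_n\frac1y(u,m_1,\dots,m_q).$$
All coordinates of $\theta$ are positive.

\begin{lemma}\label{E2}
For each $B\in\TT$, the kernels of
$$\alpha_*:H(B,X^u)\to H(B,E)\quad\text{and}\quad\alpha^*:H(E,B)\to H(X^u,B)$$
have dimension $o(y)$.
In particular, $h(\theta,B)\le0$.
\end{lemma}

\begin{proof}
A basis of the first kernel gives $s:B^\kappa\to X^u$ with $\alpha s$ null.
By \eqref{tri}, $\rho(s)\le\rho(\alpha s)+\rho(Y[-1])$.
Thus $\kappa=o(y)$ by Lemma \ref{C1} and \eqref{small}.

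In the second kernel, the elements vanishing on $E^\flat$ form a subspace of codimension $o(y)$.
A basis of this subspace gives $s:E\to B^\kappa$ with $s\alpha$ null, and $\rho(s)\le\rho(s\alpha)+\rho(Y)$.
We conclude by Lemma \ref{C1} with $A=E_1\oplus\dots\oplus E_q$.
\end{proof}

The next proposition is the central computation.

\begin{proposition}\label{E3}
For $B\in\{X,E_1,\dots,E_q\}$, we have $h(B,\theta)=\rho(B)$ and $h(\theta,B)=-\rho(B)$.
Consequently, $h(a+\lambda\theta,a+\lambda\theta)=h(a,a)$ for all $a\in\mathbb R^{q+1}$ and $\lambda\in\mathbb R$.
\end{proposition}

\begin{proof}
We first prove that, for every $B\in\TT$,
\begin{equation}\label{star}
h(B,\theta)-h(\theta,\tau B)=\rho(B).
\end{equation}
Let $r_1$ and $r_2$ be the ranks of
\begin{align*}
\beta_*&:\Hom(B,E)\to\Hom(B,Y),\\
\partial&:\Hom(X^u,\tau B)\to\Hom(Y,\tau B[1]),\qquad\partial(f)=f[1]\xi .
\end{align*}
By \eqref{AR}, $\partial$ is dual to $\xi_*:\Hom(B,Y)\to\Hom(B,X^u[1])$.
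Hence $r_1+r_2=\hom(B,Y)$.

Apart from a contribution of dimension $o(y)$ from $E^\flat$, the space $\beta_*\II(B,E)$ lies in the sum of the spaces $\Hom(E_j,Y)f$, where $f$ runs through bases of the $\II(B,E_j)$.
So it has dimension $o(y)$.
Likewise, $\partial\,\II(X^u,\tau B)$ lies in the sum of the spaces $f[1]\Hom(Y,X[1])$, where $f$ runs through a basis of $\II(X,\tau B)$.
By \eqref{AR}, each of these has dimension $\rk_Y(\tau^{-1}f)=o(y)$.

Now $r_1$ and $r_2$ are the dimensions of the cokernels of $\Hom(B,\alpha)$ and $\Hom(\alpha,\tau B)$.
We have just seen that they change by $o(y)$ when we pass to $\TT/\II$.
By Lemma \ref{E2},
\begin{align*}
r_1&=h(B,E)-u\,h(B,X)+o(y),\\
r_2&=u\,h(X,\tau B)-h(E,\tau B)+o(y).
\end{align*}
Adding these and dividing by $y$ gives \eqref{star}.

Next let $T=X\oplus E_1\oplus\dots\oplus E_q$.
We claim that $h(T,\tau T)=0$.
By Lemma \ref{D1}(1), $\EE(E,X)$ embeds into $\EE(X^u,X)=0$.
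Hence $h(X,\tau T)=h(\tau^{-1}X,T)=0$.
The inequality $h(\theta,\tau T)\le0$ now reads $\sum_{j\ge1}\theta_jh(E_j,\tau T)\le0$, which proves the claim.

For a summand $B$ of $T$, we thus have $h(\theta,\tau B)=0=h(\tau^{-1}B,\theta)$.
It remains to apply \eqref{star} to $B$ and to $\tau^{-1}B$.
\end{proof}

We also need the regularity lemma of Ivanyos, Qiao and Subrahmanyam.

\begin{lemma}[{\cite[Lemma 5.6]{IQS}}]\label{E4}
Let $\mathcal B$ be a linear space of matrices over an infinite field $k$.
The maximal rank of a member of $\mathcal B\otimes M_\ell(k)$ is divisible by $\ell$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{E1}]
Let $\varepsilon>0$ be small.
By Dirichlet's theorem, there are an integer $\lambda\ge1$ and $a\in\mathbb Z^{q+1}$ with $\|a-\lambda\theta\|<\varepsilon$.
The coordinates of $a$ are positive.
By Proposition \ref{E3}, $h(a,a)=O(\varepsilon^2)$ and $h(a,X)=-\lambda\rho(X)+O(\varepsilon)$.
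Since $h(a,a)$ is an integer, for small $\varepsilon$ we have
\begin{equation}\label{iso}
h(a,a)=0,\qquad h(a,X)<0 .
\end{equation}

Put $W(-)=\Hom(-,X[1])\oplus H(-,X)$.
For $b\in\mathbb N^{q+1}$, let $\kappa(b)$ be the least dimension of the kernel of $W(f)$, as $f$ runs through the morphisms $X^{b_0}\to\bigoplus_{j\ge1}E_j^{b_j}$.
Adding or deleting one copy of $X$ or $E_j$ changes $\kappa$ by a bounded amount.
Thus $|\kappa(b)-\kappa(b')|\le c_4\|b-b'\|$ for a constant $c_4$, and we may assume that $c_4\varepsilon<1$.
By Lemmas \ref{D1}(1) and \ref{E2}, $\kappa(u,m_1,\dots,m_q)=o(y)$.
For $\ell=\lfloor y/\lambda\rfloor$, it follows that $\kappa(\ell a)\le c_4\varepsilon\ell+o(y)$.
So $\kappa(\ell a)<\ell$ for some $\ell$.
But $\kappa(\ell a)$ is divisible by $\ell$, by Lemma \ref{E4}.
Hence $\kappa(\ell a)=0$.

Put $A=X^{\ell a_0}$ and $B=\bigoplus_{j\ge1}E_j^{\ell a_j}$.
The morphisms $f:A\to B$ with $W(f)$ injective form a nonempty open set, and they satisfy condition (a) of Lemma \ref{A3}.
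Thus one of them, say $f$, has a dense orbit under $\Aut(A)\times\Aut(B)$.
The stabilizer of $f$ is open in the kernel of
$$\End(A)\oplus\End(B)\to\Hom(A,B),\qquad(v,w)\mapsto fv-wf .$$
Comparing dimensions, we see that this linear map is surjective.
So is the induced map $H(A,A)\oplus H(B,B)\to H(A,B)$.
By \eqref{iso}, the kernel of the latter has dimension
$$h(A,A)+h(B,B)-h(A,B)=h(B,A).$$
This kernel contains the pairs $(sf,fs)$ with $s\in H(B,A)$, and $s\mapsto sf$ is injective because $W(f)$ is.
Hence these pairs exhaust the kernel.
In particular $(1,1)$ is one of them, so $f$ is invertible in $\TT/\II$.
Then $\ell\,h(a,X)=h(B,X)-h(A,X)=0$, which contradicts \eqref{iso}.
\end{proof}

\section{Countable CM representation type}\label{F}

We no longer assume that $\LL$ is discrete.
To pass from one infinite family to infinitely many, we follow Smal\o\ \cite{Sm80} and the reduction method of \cite{D87,Y}; see \cite[\S5]{LW13} for commutative rings.
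We write $\mathbf x^j=(x_1^j,\dots,x_d^j)$.

\begin{lemma}\label{F1}
Let $M,N\in\CML$, and suppose that $\mathbf x^j\End(M)=0$.
If $M/\mathbf x^{2j}M\cong N/\mathbf x^{2j}N$, then $M\cong N$.
If $M$ is indecomposable, then so is $M/\mathbf x^{2j}M$.
\end{lemma}

\begin{proof}
Put $N_i=N/(x_1^{2j},\dots,x_i^{2j})N$.
A map $M\to N_i$ has an obstruction in $\Ext^1_\LL(M,N_{i-1})$ to lifting to $N_{i-1}$.
For its reduction modulo $x_i^j$, the obstruction is multiplied by $x_i^j$, and so it vanishes.
By descending induction on $i$, each map $M\to N/\mathbf x^{2j}N$ is congruent modulo $\mathbf x^j$ to a map $M\to N$.
Both assertions now follow from Nakayama's lemma and the locality of the endomorphism ring of an indecomposable module.
\end{proof}

Regard an element of $\Rep_m$ as the countable list of coefficients of its structure matrices.
We call a subset of $\Rep_m$ \emph{constructible} if it is cut out by a constructible condition on finitely many coefficients.
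An uncountable algebraically closed field is $\aleph_1$-saturated.
Hence, for uncountable $k$, every countable cover of $\Rep_m$ by constructible subsets has a finite subcover.

\begin{lemma}\label{F2}
\begin{enumerate}[\rm(1)]
\item For each $m$, there is $j$ such that $\mathbf x^j\End(M)=0$ for all $M\in\Rep_m$.
\item If $k$ is uncountable, then the number of MCM modules of rank $m$ is finite or uncountable.
\end{enumerate}
\end{lemma}

\begin{proof}
(2) By Lemma \ref{F1}, each isomorphism class is a constructible subset of $\Rep_m$.

(1) Suppose first that $k$ is uncountable.
Let $C_j\subseteq\Rep_m$ be the set of all $M$ with $\mathbf x^j\End(M)=0$.
This condition says that each $x_i^j1_M$ factors through $\LL\otimes_SM\to M$.
So $C_j$ is a projection of the solution set of a polynomial system over $S$.
By Theorem \ref{A4} and Chevalley's theorem, its image modulo each power of $\n$ is constructible.
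By Lemma \ref{F1}, membership in $C_j$ depends only on the reduction modulo $\mathbf x^{2j}$.
Thus the $C_j$ form an increasing constructible cover, and $C_j=\Rep_m$ for some $j$.

In general, take an uncountable algebraically closed field $K\supseteq k$, and put $S_K=K[[x_1,\dots,x_d]]$ and $\LL_K=\LL\otimes_SS_K$.
By faithful flatness, it suffices to see that the Gorenstein order $\LL_K$ is an isolated singularity.
Let $\q$ be a nonmaximal prime of $S_K$, and put $\p=\q\cap S\neq\n$.
The map $S\to S_K$ has geometrically regular fibres \cite{An74}.
Hence $(\LL_\p/\rad\LL_\p)\otimes_{S_\p}(S_K)_\q$ is an Azumaya algebra over a regular ring.
By flatness, it has finite projective dimension over $(\LL_K)_\q$.
So all simple $(\LL_K)_\q$-modules have finite projective dimension, and $(\LL_K)_\q$ has finite global dimension.
Since it is a Gorenstein order, its MCM modules are projective, as required.
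\end{proof}

\begin{theorem}\label{F3}
Suppose that $\LL$ is of infinite CM representation type.
Then, for infinitely many $m$, there are infinitely many indecomposable MCM $\LL$-modules of rank $m$.
If $k$ is uncountable, then for infinitely many $m$ there are uncountably many.
\end{theorem}

\begin{proof}
By Theorem \ref{E1}, there is an infinite set $\mathcal M$ of nonprojective indecomposables of bounded rank.
If $k$ is uncountable, we may take $\mathcal M$ uncountable by Lemma \ref{F2}(2).
Let $m$ be any bound for these ranks.
It suffices to find a set of indecomposables of a common rank greater than $m$ which has the cardinality of $\mathcal M$.

Choose $j\ge1$ as in Lemma \ref{F2}(1) for all ranks up to $m$, and put $b=m\dim_kS/\mathbf x^{2j}$.
We claim that each $M\in\mathcal M$ is within distance $2^b$, in the AR quiver of $\TT$, of a summand of $L$ or of a module of rank greater than $m$.
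Suppose not.
Take $M\to L$ whose composite to $\LL/\rad\LL$ is nonzero, and factor it repeatedly through left almost split maps in $\CML$.
The terms passing through a projective module vanish in $\LL/\rad\LL$.
We thus obtain a chain of $2^b$ nonisomorphisms between indecomposables of rank at most $m$ whose composite is nonzero modulo $\n$.
Modulo $\mathbf x^{2j}$, the modules remain indecomposable by Lemma \ref{F1}, they have length at most $b$, and the maps remain nonisomorphisms.
By the Harada--Sai lemma (see \cite[\S4]{LW13}), a composite of $2^b-1$ such maps is zero.
This proves the claim.

The AR quiver is locally finite, and $L$ has finitely many indecomposable summands.
Hence the modules of rank greater than $m$ reached in this way form a set of the same cardinality as $\mathcal M$.
Their ranks are bounded, because Lemma \ref{A1} bounds $|\tau^{\pm1}N|$, and so the ranks of the neighbours of an indecomposable $N$, by a multiple of $\rank N$.
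One of these finitely many ranks gives the required set.
\end{proof}

We close with the consequences for the two problems considered in \cite{HY}.

\begin{corollary}\label{F4}
Suppose that $k$ is uncountable, and let $\LL$ be any Gorenstein $R$-order.
\begin{enumerate}[\rm(1)]
\item If $\LL$ is of countably infinite CM representation type, then it is not an isolated singularity.
\item $\operatorname{KGdim}\operatorname{mod}\underline{\mathcal C}(\LL)\neq1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) This is contained in Theorem \ref{F3}.

(2) Suppose that the dimension is $1$.
Then $\LL$ is an isolated singularity by \cite[Theorem 1.2]{HY}, and it is not of uncountable type by \cite[Theorem 1.3]{HY}.
It is not of finite type either, since the dimension would then be $0$.
This contradicts (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{An74} M. Andr\'e, \emph{Localisation de la lissit\'e formelle}, Manuscripta Math. \textbf{13} (1974), 297--307.

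\bibitem{A78} M. Auslander, \emph{Functors and morphisms determined by objects}, Lecture Notes in Pure and Appl. Math. \textbf{37}, Dekker, 1978, 1--244.

\bibitem{Ba85} R. Bautista, \emph{On algebras of strongly unbounded representation type}, Comment. Math. Helv. \textbf{60} (1985), 392--399.

\bibitem{BGRS} R. Bautista, P. Gabriel, A. V. Roiter and L. Salmer\'on, \emph{Representation-finite algebras and multiplicative bases}, Invent. Math. \textbf{81} (1985), 217--285.

\bibitem{Bo85} K. Bongartz, \emph{Indecomposables are standard}, Comment. Math. Helv. \textbf{60} (1985), 400--410.

\bibitem{CL21} J. Chuang and A. Lazarev, \emph{Rank functions on triangulated categories}, J. Reine Angew. Math. \textbf{781} (2021), 127--164.

\bibitem{CB94} W. Crawley-Boevey, \emph{Additive functions on locally finitely presented Grothendieck categories}, Comm. Algebra \textbf{22} (1994), 1629--1639.

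\bibitem{D87} E. Dieterich, \emph{Reduction of isolated singularities}, Comment. Math. Helv. \textbf{62} (1987), 654--676.

\bibitem{GR92} P. Gabriel and A. V. Roiter, \emph{Representations of finite-dimensional algebras}, Encyclopaedia Math. Sci. \textbf{73}, Springer, 1992.

\bibitem{HPR} D. Happel, U. Preiser and C. M. Ringel, \emph{Vinberg's characterization of Dynkin diagrams using subadditive functions with application to $D\mathrm{Tr}$-periodic modules}, Lecture Notes in Math. \textbf{832}, Springer, 1980, 280--294.

\bibitem{HY} N. Hiramatsu and Y. Yoshino, \emph{Krull--Gabriel dimension and Cohen--Macaulay representations}, arXiv:2608.04491.

\bibitem{HL03} C. Huneke and G. J. Leuschke, \emph{Local rings of countable Cohen--Macaulay type}, Proc. Amer. Math. Soc. \textbf{131} (2003), 3003--3007.

\bibitem{IQS} G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, \emph{Non-commutative Edmonds' problem and matrix semi-invariants}, Comput. Complexity \textbf{26} (2017), 717--763; arXiv:1508.00690.

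\bibitem{KW11} R. Karr and R. Wiegand, \emph{Direct-sum behavior of modules over one-dimensional rings}, Commutative algebra: Noetherian and non-Noetherian perspectives, Springer, 2011, 251--275.

\bibitem{Kr98} H. Krause, \emph{Generic modules over Artin algebras}, Proc. London Math. Soc. (3) \textbf{76} (1998), 276--306.

\bibitem{LW13} G. J. Leuschke and R. Wiegand, \emph{Brauer--Thrall theory for maximal Cohen--Macaulay modules}, Commutative algebra, Springer, 2013, 577--592; arXiv:1211.3172.

\bibitem{NR} L. A. Nazarova and A. V. Roiter, \emph{Categorical matrix problems and the Brauer--Thrall conjecture} (Russian), Naukova Dumka, Kiev, 1973.

\bibitem{PP75} G. Pfister and D. Popescu, \emph{Die strenge Approximationseigenschaft lokaler Ringe}, Invent. Math. \textbf{30} (1975), 145--174.

\bibitem{PR91} D. Popescu and M. Roczen, \emph{The second Brauer--Thrall conjecture for isolated singularities of excellent hypersurfaces}, Manuscripta Math. \textbf{71} (1991), 375--383.

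\bibitem{Ri} C. M. Ringel, \emph{The ladder construction of Pr\"ufer modules}, Rev. Un. Mat. Argentina \textbf{48} (2007), no. 2, 47--65.

\bibitem{Sm80} S. O. Smal\o, \emph{The inductive step of the second Brauer--Thrall conjecture}, Canad. J. Math. \textbf{32} (1980), 342--349.

\bibitem{St} B. Stone, \emph{Non-Gorenstein isolated singularities of graded countable Cohen--Macaulay type}, arXiv:1307.6206.

\bibitem{Y} Y. Yoshino, \emph{Cohen--Macaulay modules over Cohen--Macaulay rings}, London Math. Soc. Lecture Note Ser. \textbf{146}, Cambridge Univ. Press, 1990.

\bibitem{Z00} G. Zwara, \emph{Degenerations of finite-dimensional modules are given by extensions}, Compositio Math. \textbf{121} (2000), 205--218.

\end{thebibliography}

\end{document}
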